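\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\divr}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Eventually regular weak solutions]{Eventually regular weak solutions of the Navier-Stokes equations in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
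We prove that, in every space dimension, weak solutions of the Navier-Stokes equations with $L^2$ data become smooth after a finite time. This holds for all Leray-Hopf solutions with the strong energy inequality and for all limits of Leray's approximation. We treat the whole space, the torus, the half-space, and smooth bounded and exterior domains. The result was known up to dimension four. In the absence of a boundary we also allow the dissipation $(-\Delta)^\alpha$ with arbitrarily small $\alpha>0$, and even logarithmic dissipation, where we find the sharp exponent on the torus. The proof applies to three-dimensional Hall-magnetohydrodynamics as well. Like Wu, we record the energy lost in the approximation by defect measures and carry them through an iteration over scales, which here takes place in frequency.
\end{abstract}

\maketitle

\section{The Navier-Stokes equations at large times}

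\subsection{Introduction}

Let $n\ge2$ and $\alpha>0$. We consider the incompressible Navier-Stokes equations
\begin{equation}\label{NS}
\begin{aligned}
\partial_tu+(-\Delta)^\alpha u+(u\cdot\nabla)u+\nabla p&=0\qquad\text{in }\Omega\times\,]0,\infty[,\\
\divr u&=0,
\end{aligned}
\end{equation}
with $u(\cdot,0)=u_0$. The classical case is $\alpha=1$. At first $\Omega$ is $\R^n$ or $\T^n=\R^n/2\pi\Z^n$. We write $H$ for the space of solenoidal $L^2$ fields, with mean zero in the periodic case, and $\|\cdot\|$ for the $L^2$ norm.

A \emph{Leray-Hopf solution} is a distributional solution which is weakly continuous with values in $H$ and satisfies
\begin{equation}\label{SEI}
\|u(t)\|^2+2\int_s^t\|(-\Delta)^{\alpha/2}u\|^2\,dt'\le\|u(s)\|^2\qquad\text{for all }t\ge s
\end{equation}
with $s=0$. It has the \emph{strong energy inequality} if \eqref{SEI} also holds for almost every $s>0$. The constructions of Leray \cite{Leray} and Hopf \cite{Hopf} give Leray-Hopf solutions for all $u_0\in H$. On the torus and on bounded domains they give the strong energy inequality too. For $\alpha\ge\frac{n+2}4$ the equations are globally regular \cite{Lions}, so our concern is the range $\alpha<\frac{n+2}4$.

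Leray proved that his solutions in $\R^3$ are smooth for $t>C\|u_0\|^4$, whatever happens earlier. This property is called \emph{eventual regularity}. Kato \cite{Kato} obtained it in $\R^4$. For domains in low dimensions see Heywood \cite{Heywood} and Miyakawa and Sohr \cite{MS}. For fractional dissipation in $\R^3$ it was proved by Jiu and Wang \cite{JW} when $\alpha\ge\frac56$; see also Colombo and Haffter \cite{CH}. The classical argument uses \eqref{SEI} to find a time at which $u$ is small in $\dot H^\alpha$, and starts a strong solution there. It requires $\dot H^\alpha$ to be at least critical, that is, $\alpha\ge\frac{n+2}{6}$. For $\alpha=1$ this means $n\le4$.

A second approach to regularity is the local theory of Caffarelli, Kohn and Nirenberg \cite{CKN}, which Tang and Yu \cite{TY} extended to $\alpha>\frac34$ in $\R^3$. It rests on a local energy inequality with a cubic flux, and the energy controls this flux only if $\alpha\ge\frac n4$. At the endpoint $n=4$, $\alpha=1$ the flux is bounded but not compact. Wu \cite{Wu} dealt with this case by attaching defect measures to the weak limit. He bounded the defect of the cubic term by the defect of the dissipation, and ran the regularity iteration for the resulting \emph{weak solution set}.

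Neither approach reaches the classical equations in dimension $n\ge5$. In $\R^n$ there is then a further obstacle. Energy might escape to spatial infinity along the approximation, and to our knowledge even the strong energy inequality is not available for the limit. Decay in $L^2$ is known in all dimensions \cite{KM,Wiegner}, but $L^2$ is a supercritical norm.

\smallskip
\textbf{Open question:} Do the solutions of Leray and Hopf become smooth after a finite time when $n\ge5$? Do they when $n=3$ and $\alpha$ is small?
\smallskip

Cheskidov and Luo \cite{CL} point out that for $n\ge5$ no weak solutions with partial regularity, in space-time or in time, were known to exist. Those which they construct lie outside the Leray-Hopf class. Colombo and Haffter \cite{CH} observe that eventual regularity holds for the surface quasi-geostrophic equation with dissipation of any order, thanks to a maximum principle, and that this argument does not appear to apply to \eqref{NS}.

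\subsection{New observations, main results, and outline}

We answer both questions affirmatively. From \cite{Wu} we take the notion of a weak solution set, which keeps the defect measures as part of the solution. We dominate the cubic term by a small factor times the dissipation, and include the defects in every step of the iteration. Since localization in space is unavailable, we localize in frequency. Our observations are these.
\begin{enumerate}[leftmargin=*]
\item The energy above frequency $N$, counted together with its defect, satisfies an energy inequality in every dimension. Its flux is controlled by the same quantities at the frequencies $N/4,N/16,\dots$
\item This system of inequalities is triangular. Smallness at one frequency therefore passes to the next after a delay of order $N^{-2\alpha}$, with no information on higher frequencies. The delays are summable.
\end{enumerate}

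Weak solution sets $(u,\omega,\lambda)$ are introduced in Definition \ref{def:set}. Every Leray-Hopf solution with the strong energy inequality gives one, with $\omega=\lambda=0$. Every limit of Leray's regularization or of the Fourier truncation also gives one.

\begin{theorem}\label{thm:main}
Let $n\ge2$, $0<\alpha<\frac{n+2}4$, and let $\Omega$ be $\R^n$ or $\T^n$. For every $u_0\in H$ there is a weak solution set of \eqref{NS}. For every such set, $u$ is a Leray-Hopf solution which is smooth in $\Omega\times\,]T_*,\infty[$, where
\[
T_*=C(n,\alpha)\,\|u_0\|^{\frac{4\alpha}{n+2-4\alpha}}.
\]
Moreover, for all $\sigma>0$ and $t>T_*$,
\begin{equation}\label{decay}
\|u(t)\|_{\dot H^\sigma}\le C(n,\alpha,\sigma)\,t^{-\frac{\sigma}{2\alpha}}\|u_0\|.
\end{equation}
\end{theorem}

The exponent in $T_*$ is the one dictated by scaling. For $n=3$, $\alpha=1$ it is Leray's. In the presence of a boundary we need a different iteration, which gives the next result.

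\begin{theorem}\label{thm:domain}
Let $n\ge3$ and $\alpha=1$. Let $\Omega\subset\R^n$ be a half-space, or a bounded or exterior domain with smooth boundary, and impose $u=0$ on $\partial\Omega$. For every $u_0\in L^2_\sigma(\Omega)$ there is a weak solution set, in the sense of Section \ref{sec:domain}. For every such set, $u$ is smooth in $\overline\Omega\times\,]T_*,\infty[$ for some $T_*<\infty$. In particular this holds for every Leray-Hopf solution with the strong energy inequality. One can take $T_*=C(\Omega)\log(2+\|u_0\|)$ in a bounded domain and $T_*=C(n)\|u_0\|^{4/(n-2)}$ in the half-space.
\end{theorem}

Section \ref{sec:sets} constructs weak solution sets and proves their energy inequalities. Section \ref{sec:reg} contains the two iterations and the proofs of all the theorems.

\subsection{Connection with the Euler equations}

For small $\alpha$ the system \eqref{NS} shares the flexibility of the Euler equations: rough, nonunique solutions obeying \eqref{SEI} exist for short times \cite{CDD}. By Theorem \ref{thm:main} they cannot stay rough. In fact much less than a power of the Laplacian suffices. Replace $(-\Delta)^\alpha$ by the Fourier multiplier $L=m(|D|)$, where
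\begin{equation}\label{m}
\begin{gathered}
m:[0,\infty[\,\to[0,\infty[\ \text{ is continuous, nondecreasing, unbounded,}\\
\text{positive on $]0,\infty[$, and of at most polynomial growth.}
\end{gathered}
\end{equation}

\begin{theorem}\label{thm:log}
Let $\Omega$ be $\R^n$ or $\T^n$, $n\ge2$. Assume \eqref{m} and
\[
I(N):=\int_N^\infty\frac{d\rho}{\rho\,m(\rho)}<\infty\qquad\text{for }N>0 .
\]
There are $\varepsilon,C>0$, depending only on $n$, with the following property. If $N^{1+n/2}\|u_0\|\le\varepsilon m(N)$ for some $N>0$, then for every weak solution set $u$ is smooth for $t>CI(N)$. On $\T^n$, $u$ is eventually smooth for every $u_0\in H$.
\end{theorem}

This covers $m(\rho)=\log^a(e+\rho)$ for all $a>1$. On $\T^n$ the conclusion is false for $0<a\le1$. Indeed, the shear flow
\[
u(x,t)=e_1\sum_{j\ge1}j^{-1}e^{-tm(j)}\sin(jx_2)
\]
is a solution with the energy equality, and it is not $C^\infty$ at any time.

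\subsection{Connection with scalar equations and shell models}

Eventual regularity for the supercritical quasi-geostrophic equation is due to Silvestre \cite{Silvestre}, Dabkowski \cite{Dab} and Kiselev \cite{Kis}. Their proofs use the scalar structure of that equation, while ours uses only the energy. Our summable sequence of waiting times is modelled on De Giorgi's method, as in \cite{CV}, with frequency tails in place of level sets.

The flux estimate in Lemma \ref{lem:flux} is a form of the locality estimate of Cheskidov, Constantin, Friedlander and Shvydkoy \cite{CCFS}. Recursions for tail energies were used by Barbato, Morandin and Romito \cite{BMR} to prove global regularity for slightly supercritical dissipation. Bounding the dissipation below by the energy at high frequency goes back to Schonbek \cite{Schonbek}. On domains we combine Serrin's comparison with strong solutions \cite{Serrin} with a splitting of the data in the spirit of Calder\'on \cite{Cal}, repeated infinitely often.

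\subsection{Connection with magnetohydrodynamics}

The Hall-magnetohydrodynamic system in $\R^3$ or $\T^3$ reads
\begin{equation}\label{Hall}
\begin{aligned}
\partial_tu-\Delta u+(u\cdot\nabla)u-(B\cdot\nabla)B+\nabla p&=0,\\
\partial_tB-\Delta B+(u\cdot\nabla)B-(B\cdot\nabla)u+\curl(\curl B\times B)&=0,\\
\divr u=\divr B&=0.
\end{aligned}
\end{equation}
It has global weak solutions \cite{CDL}, whose energy decay was studied in \cite{CS}. The critical Sobolev space for the Hall term is $\dot H^{3/2}$, so the classical argument already fails in the physical dimension.

\begin{theorem}\label{thm:hall}
Let $u_0,B_0\in H$ and $E_0=\|u_0\|^2+\|B_0\|^2$. Then \eqref{Hall} has a weak solution set, and for every such set $(u,B)$ is smooth for $t>C(E_0^2+E_0^{2/3})$. Here $C$ is an absolute constant. This applies in particular to every Leray-Hopf solution with the strong energy inequality.
\end{theorem}

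\section{Weak solution sets and localized energy inequalities}\label{sec:sets}

In this section $\Omega$ is $\R^n$ or $\T^n$, and $L=m(|D|)$ satisfies \eqref{m}. Let $\PP$ be the Leray projection and $Q(w)=\PP\divr(w\otimes w)$. The equation becomes
\begin{equation}\label{abs}
\partial_tu+Lu+Q(u)=0 .
\end{equation}
We write $P_N$ for the sharp projection onto the frequencies $|\xi|\le N$, and we set $\beta=1+\frac n2$. Bernstein's inequality and its dual give, for all $N>0$,
\begin{equation}\label{bern}
\|\nabla P_Nw\|_{L^\infty}\le CN^\beta\|w\|,\qquad \|P_NQ(w)\|\le CN^\beta\|w\|^2 .
\end{equation}

\subsection{Approximate solutions and weak compactness}

\begin{definition}\label{def:approx}
An \emph{approximating sequence} consists of weakly continuous maps $u_k:[0,\infty[\,\to H$ such that
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item $u_k(0)\to u_0$ in $H$;
\item for $s=0$ and almost every $s>0$, and for all $t\ge s$,
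\[
\|u_k(t)\|^2+2\int_s^t\|L^{1/2}u_k\|^2dt'\le\|u_k(s)\|^2;
\]
\item the residual $r_k=\partial_tu_k+Lu_k+Q(u_k)$ satisfies $P_Nr_k\to0$ in $L^1(0,T;H)$ for all $N,T>0$.
\end{enumerate}
We denote by $\G$ the set of times $s$ for which (b) holds for every $k$. It contains $0$ and has full measure.
\end{definition}

By (b), the high frequencies are uniformly small on average:
\begin{equation}\label{tail}
\int_0^\infty\|(1-P_N)u_k\|^2dt\le\frac{\|u_k(0)\|^2}{2m(N)} .
\end{equation}

Approximating sequences exist for every $u_0\in H$. The Fourier truncation
\[
\partial_tu_k+Lu_k+P_kQ(u_k)=0,\qquad u_k(0)=P_ku_0,
\]
is an ordinary differential equation in $P_kH$ with a locally Lipschitz vector field. Its solution satisfies (b) with equality, so it is global, and $P_Nr_k=0$ for $k\ge N$. Leray's regularization, with drift $\eta_k*u_k$ for standard mollifiers $\eta_k$, is a second example. There $\|P_Nr_k\|\le CN^\beta\|u_k-\eta_k*u_k\|\,\|u_k\|$, and (c) follows from \eqref{tail}. A third example is the constant sequence given by a Leray-Hopf solution with the strong energy inequality.

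\begin{lemma}\label{lem:limit}
Along a subsequence, $u_k(t)\rightharpoonup u(t)$ in $H$ for every $t\ge0$, and $u$ is a Leray-Hopf solution of \eqref{abs}.
\end{lemma}

\begin{proof}
By (c) and \eqref{bern}, each $P_Nu_k$ is absolutely continuous in $H$, and
\begin{equation}\label{equi}
\|P_N(u_k(t)-u_k(s))\|\le C_N|t-s|+o(1)\qquad(k\to\infty),
\end{equation}
locally uniformly in $s$ and $t$. The Arzel\`a-Ascoli argument gives the subsequence and a weakly continuous limit. The operator $P_N:H\to L^2_{\rm loc}$ is compact, so \eqref{tail} implies that $u_k\to u$ locally in $L^2$ in space-time. Since $u_k\otimes u_k$ is bounded in $L^\infty_tL^1_x$, it converges to $u\otimes u$ against test functions which vanish at spatial infinity. Thus $u$ solves \eqref{abs}. The energy inequality from $s=0$ follows by lower semicontinuity.
\end{proof}

\subsection{Concentration-compactness in frequency}

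For $w\in H$ let $\mu[w]$ be the distribution of its energy over frequencies. This is the measure on the compact interval $[0,\infty]$ given by
\[
\int\varphi\,d\mu[w]=\langle\varphi(|D|)w,w\rangle,\qquad\varphi\in C([0,\infty]).
\]

\begin{lemma}\label{lem:cc}
There are nonnegative finite measures $\omega_t$ on $[0,\infty]$, for $t\in\G$, and $\lambda$ on $[0,\infty]\times[0,\infty[$, such that along a further subsequence
\begin{align}
\mu[u_k(t)]&\rightharpoonup\mu_t:=\mu[u(t)]+\omega_t\qquad\text{for every }t\in\G,\label{cc1}\\
m\,\mu[u_k(t)]\,dt&\rightharpoonup m\,\mu[u(t)]\,dt+\lambda .\label{cc2}
\end{align}
The convergence is against continuous functions with compact support. Moreover,
\begin{equation}\label{cc3}
m\,\omega_t\,dt\le\lambda .
\end{equation}
\end{lemma}

\begin{proof}
For $\varphi\in C_c([0,\infty[)$ the functions $t\mapsto\int\varphi\,d\mu[u_k(t)]$ are bounded, and by \eqref{equi} they are asymptotically equicontinuous. We may therefore assume that they converge for all $t$ and all $\varphi$ in a countable dense family. The total masses $\|u_k(t)\|^2$ are nonincreasing on $\G$. By Helly's theorem we may assume that they converge at every point of $\G$. Hence $\mu[u_k(t)]$ converges on $[0,\infty]$ for $t\in\G$.

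Write $u_k=u+(u_k-u)$. The mixed terms tend to zero by weak convergence, which gives \eqref{cc1} with $\omega_t=\lim\mu[u_k(t)-u(t)]$. The measures $m\,\mu[u_k(t)-u(t)]\,dt$ have bounded mass. Let $\lambda$ be a subsequential limit. Since $L^{1/2}u_k\rightharpoonup L^{1/2}u$ in $L^2_{t,x}$, the mixed terms vanish again, and \eqref{cc2} follows. Finally, dominated convergence gives $\min\{m,R\}\,\omega_t\,dt\le\lambda$ for every $R$, and we let $R\to\infty$.
\end{proof}

\begin{definition}\label{def:set}
A \emph{weak solution set} of \eqref{abs} is a triple $(u,\omega,\lambda)$ obtained from an approximating sequence through Lemmas \ref{lem:limit} and \ref{lem:cc}.
\end{definition}

On $\R^n$ the measure $\omega_t$ may charge finite frequencies, where it records energy that has escaped to spatial infinity. We do not know that this energy cannot return. For this reason the inequalities below are stated for $\mu_t$, and not for $\mu[u(t)]$.

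\subsection{Localized energy inequalities}

Fix a smooth nondecreasing function $\psi$ with $\psi=0$ on $[0,1]$ and $\psi=1$ on $[2,\infty]$. Put $\psi_N(\rho)=\psi(\rho/N)$ and $S_N=1-\psi_N(|D|)$. Then $S_N$ is convolution over $\R^n$ with $K_N(x)=N^nK(Nx)$, where $K$ is a radial Schwartz function. For $t\in\G$ define
\begin{equation}\label{quant}
\begin{gathered}
E(t)=\mu_t([0,\infty]),\qquad E_N(t)=\int\psi_N\,d\mu_t,\\
\Gamma_N(t)=\sum_{i\ge0}(4^{-i}N)^\beta E_{4^{-i}N}(t)^{1/2}.
\end{gathered}
\end{equation}
The function $E$ is nonincreasing on $\G$, with $E(0)=\|u_0\|^2$. Also $E_N\le E$, and $E_N$ is nonincreasing in $N$. We write $E_N[w]$ and $\Gamma_N[w]$ for the same quantities formed with $\mu[w]$.

We first bound the flux through frequency $N$. Let $b(v,w,z)=\int(v\cdot\nabla w)\cdot z\,dx$. For solenoidal $v$ this form is antisymmetric in $w$ and $z$, and we use this to define it when only $z$ is smooth.

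\begin{lemma}\label{lem:flux}
For $v,w\in H$ and $N>0$,
\[
|b(v,w,S_Nw)|\le C(n)\big(\Gamma_{N/4}[v]+\Gamma_{N/4}[w]\big)\big(E_{N/4}[v]+E_{N/4}[w]\big).
\]
\end{lemma}

\begin{proof}
Both sides are continuous on $H\times H$, so we may assume that $v$ and $w$ have bounded spectrum. Put $w^\flat=P_{N/2}w$ and $w^\sharp=w-w^\flat$, and likewise for $v$. The set $0<|\xi|\le N/2$ is the union of the shells $2R<|\xi|\le8R$ with $R=4^{-i}N$, $i\ge2$. The energy of $w$ in such a shell is at most $E_R[w]$. With \eqref{bern} we obtain
\begin{equation}\label{lowhigh}
\|w^\sharp\|^2\le E_{N/4}[w],\qquad
\|\nabla w^\flat\|_{L^\infty}+N^\beta\|w^\sharp\|\le C\,\Gamma_{N/4}[w].
\end{equation}

Since $S_Nw=w^\flat+S_Nw^\sharp$, antisymmetry gives
\begin{equation}\label{split}
b(v,w,S_Nw)=-b(v,w^\flat,(1-S_N)w^\sharp)+b(v,w^\sharp,S_Nw^\sharp).
\end{equation}
Insert $v=v^\flat+v^\sharp$. The field $v^\flat\cdot\nabla w^\flat$ has spectrum in $|\xi|\le N$, so $b(v^\flat,w^\flat,(1-S_N)w^\sharp)=0$. Next,
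\begin{align*}
|b(v^\sharp,w^\flat,(1-S_N)w^\sharp)|&\le\|\nabla w^\flat\|_{L^\infty}\|v^\sharp\|\,\|w^\sharp\|,\\
|b(v^\sharp,w^\sharp,S_Nw^\sharp)|&\le\|\nabla S_Nw^\sharp\|_{L^\infty}\|v^\sharp\|\,\|w^\sharp\|\le CN^\beta\|v^\sharp\|\,\|w^\sharp\|^2 .
\end{align*}
In the remaining term $S_N$ is symmetric and $v^\flat\cdot\nabla$ is antisymmetric. Hence
\[
b(v^\flat,w^\sharp,S_Nw^\sharp)=\tfrac12\big\langle[S_N,v^\flat\cdot\nabla]w^\sharp,w^\sharp\big\rangle,
\]
where
\[
[S_N,v^\flat\cdot\nabla]w^\sharp(x)=\int_{\R^n}\nabla K_N(x-y)\cdot\big(v^\flat(y)-v^\flat(x)\big)\,w^\sharp(y)\,dy .
\]
The integral $\int|x||\nabla K_N|\,dx$ does not depend on $N$. By Young's inequality the term is at most $C\|\nabla v^\flat\|_{L^\infty}\|w^\sharp\|^2$. Now apply \eqref{lowhigh} to $v$ and $w$.
\end{proof}

\begin{proposition}\label{prop:lei}
There is $C_1=C_1(n)$ such that every weak solution set satisfies, for all $N>0$ and all $s<t$ in $\G$,
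\begin{equation}\label{lei}
E_N(t)+2m(N)\int_s^tE_N\,dt'\le E_N(s)+C_1\int_s^t\Gamma_{N/4}\,E_{N/4}\,dt' .
\end{equation}
\end{proposition}

\begin{proof}
Since $P_{2N}u_k$ is absolutely continuous,
\[
\frac d{dt}\langle S_Nu_k,u_k\rangle=2\langle r_k-Lu_k-Q(u_k),S_Nu_k\rangle .
\]
Integrate over $[s,t]$ and subtract from (b). By (c) and Lemma \ref{lem:flux},
\begin{multline*}
E_N[u_k(t)]+2\int_s^t\!\!\int\psi_Nm\,d\mu[u_k]\,dt'\\
\le E_N[u_k(s)]+C_1\int_s^t\Gamma_{N/4}[u_k]\,E_{N/4}[u_k]\,dt'+o(1).
\end{multline*}
By \eqref{cc1} and dominated convergence, in the sum defining $\Gamma$ and in time, the right side tends to the right side of \eqref{lei}. By \eqref{cc2}, the lower limit of the double integral on the left is at least
\[
\int_s^t\!\!\int\psi_Nm\,d\mu[u]\,dt'+\iint_{[0,\infty]\times]s,t[}\psi_N\,d\lambda .
\]
This is at least $m(N)\int_s^tE_N\,dt'$, by \eqref{cc3} and because $m\ge m(N)$ on the support of $\psi_N$.
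\end{proof}

\begin{remark}
For a general approximating sequence the error $o(1)$ is not uniform in $N$, and the $u_k$ need not ever be smooth. As in \cite{Wu}, we pass to the limit first and iterate afterwards.
\end{remark}

\section{Eventual regularity theory}\label{sec:reg}

\subsection{Propagation of smallness to high frequencies}

To include the Hall term later, we allow $C_1$ in \eqref{lei} to be replaced by a function $g(N)$. For \eqref{abs} we have $g\equiv C_1$. We fix
\[
\theta=4^{-2\beta-1},\qquad\text{so that}\quad4^\beta\theta^{1/2}=\tfrac12 .
\]

\begin{proposition}\label{prop:iter}
Let $t_0\in\G$, $N_0>0$ and $N_j=4^jN_0$. Suppose that positive numbers $\theta_j$ satisfy
\begin{equation}\label{small}
\frac{3g(N_j)}{m(N_j)}\,N_0^\beta E(t_0)^{1/2}\le\theta_j\le\theta\qquad\text{for all }j\ge1,
\end{equation}
and put
\[
t_j=t_0+\sum_{i=1}^j\frac{\log(2/\theta_i)}{2m(N_i)} .
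\]
Then for all $j\ge0$ and all $t\in\G$ with $t>t_j$,
\begin{align}
E_{N_j}(t)&\le\theta_1\cdots\theta_j\,E(t_0),\label{indA}\\
\Gamma_{N_j}(t)&\le3N_0^\beta E(t_0)^{1/2}.\label{indB}
\end{align}
\end{proposition}

\begin{proof}
The inequality $\eqref{indA}_0$ holds because $E_N(t)\le E(t)\le E(t_0)$. We prove the others by induction.

\smallskip
\noindent\textbf{Claim 1:} \emph{The inequalities $\eqref{indA}_i$ for $0\le i\le j$ imply $\eqref{indB}_j$.}

Let $t>t_j$. At the frequencies $4^iN_0$ with $i\le0$ we use the bound $E(t_0)$. At the others we use \eqref{indA} and $\theta_i\le\theta$. This gives
\[
\Gamma_{N_j}(t)\le N_0^\beta E(t_0)^{1/2}\Big(\sum_{i\le0}4^{i\beta}+\sum_{i=1}^j2^{-i}\Big)\le3N_0^\beta E(t_0)^{1/2}.
\]

\smallskip
\noindent\textbf{Claim 2:} \emph{The inequalities $\eqref{indA}_j$ and $\eqref{indB}_j$ imply $\eqref{indA}_{j+1}$.}

Write $N=N_{j+1}$ and $a=\theta_1\cdots\theta_jE(t_0)$. By the hypotheses and \eqref{small}, at all times in $\G$ after $t_j$ we have
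\[
E_N\le E_{N/4}\le a,\qquad g(N)\,\Gamma_{N/4}E_{N/4}\le m(N)\,\theta_{j+1}\,a .
\]
Given $t\in\G$ with $t>t_{j+1}$, choose $s\in\G$ with $s>t_j$ and $t-s\ge t_{j+1}-t_j$. Then \eqref{lei} and Lemma \ref{lem:gronwall} give
\[
E_N(t)\le e^{-2m(N)(t-s)}a+\tfrac12\theta_{j+1}a\le\theta_{j+1}a .
\]
This proves the claim and the proposition.
\end{proof}

Sobolev norms are recovered from the tails. Since $\mu[u(t)]\le\mu_t$, we have for $t\in\G$ and $\sigma>0$
\begin{equation}\label{sob}
\|u(t)\|_{\dot H^\sigma}^2\le(2N_0)^{2\sigma}E(t)+\sum_{j\ge0}(2N_{j+1})^{2\sigma}E_{N_j}(t).
\end{equation}
Suppose that $u$ is bounded in every $H^\sigma$ at almost all times of an open interval. By weak continuity the same bounds hold at all times of the interval. The equation then bounds all time derivatives, so $u$ is smooth there.

\subsection{Regularity results without boundary}

\begin{proof}[Proof of Theorem \ref{thm:main}]
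Existence was shown in Section \ref{sec:sets}. Let $m(\rho)=\rho^{2\alpha}$, $t_0=0$ and $\theta_j=4^{-\alpha j}\theta$. Condition \eqref{small} holds as soon as
\begin{equation}\label{N0}
3C_1N_0^{\beta-2\alpha}\|u_0\|\le\theta .
\end{equation}
The times $t_j$ increase to $c_0N_0^{-2\alpha}$, where
\[
c_0=\frac12\sum_{i\ge1}4^{-2\alpha i}\log\big(2\cdot4^{\alpha i}/\theta\big)<\infty .
\]
Given $t>0$, define $N_0$ by $c_0N_0^{-2\alpha}=t/2$. Since $\beta>2\alpha$, condition \eqref{N0} is equivalent to $t\ge C\|u_0\|^{2\alpha/(\beta-2\alpha)}=T_*$. In that case \eqref{indA} and \eqref{sob} give, for all $t'\in\G$ with $t'>t/2$,
\[
\|u(t')\|^2_{\dot H^\sigma}\le C_\sigma N_0^{2\sigma}\|u_0\|^2\sum_{j\ge0}4^{2\sigma j-\alpha j(j+1)/2}.
\]
The series converges for every $\sigma$. This proves smoothness and \eqref{decay}.
\end{proof}

\begin{remark}
After time $T_*$ the solution satisfies the energy equality, so the theorem applies to it again with no defect. For $t>2T_*$ we may therefore replace $\|u_0\|$ in \eqref{decay} by $\|u(t/2)\|$. Any decay rate for the energy thus passes to all derivatives, with the gain of the linear equation.
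\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:log}]
Take $\varepsilon=\theta/(3C_1)$, $N_0=N$ and $t_0=0$. Since $m$ is nondecreasing,
\[
\sum_{j\ge1}\frac1{m(N_j)}\le\frac{I(N)}{\log4}.
\]
Let $C=\log(2/\theta)/(2\log4)$, and fix $T>CI(N)$ and $\sigma>0$. Put $\theta_j=\theta$ for $j\le J$ and $\theta_j=4^{-2\sigma}\theta$ for $j>J$. If $J$ is large, then \eqref{small} holds because $m(N_j)\to\infty$. Also $\sup_jt_j<T$ for large $J$, because the series above converges. By \eqref{indA} and \eqref{sob}, $u$ is bounded in $H^\sigma$ for $t>T$. Since $\sigma$ and $T$ are arbitrary, the first assertion follows.

On $\T^n$ we have $\|L^{1/2}w\|^2\ge m(1)\|w\|^2$ for $w\in H$. So (b) and Lemma \ref{lem:gronwall} give $E(t)\le e^{-2m(1)t}\|u_0\|^2$. Repeat the argument with $N_0=1$, from a time $t_0\in\G$ with $E(t_0)^{1/2}\le\varepsilon m(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hall}]
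Write \eqref{Hall} in the form \eqref{abs} for $U=(u,B)\in H\times H$, with $m(\rho)=\rho^2$ and $\beta=\frac52$. For solenoidal $B$,
\begin{equation}\label{lorentz}
\curl B\times B=\divr(B\otimes B)-\tfrac12\nabla|B|^2 .
\end{equation}
So, apart from $\PP$, the nonlinearity $Q(U)$ consists of first and second derivatives of quadratic expressions in $U$. We have $\|P_NQ(U)\|\le C(1+N)N^\beta\|U\|^2$, and $\langle Q(U),U\rangle=0$ if $U$ has bounded spectrum. Hence Definitions \ref{def:approx} and \ref{def:set}, the Fourier truncation, and Lemmas \ref{lem:limit} and \ref{lem:cc} apply unchanged.

It remains to estimate the flux. With $z^\pm=u\pm B$ and $c(B_1,B_2,B_3)=\int(\curl B_1\times B_2)\cdot\curl B_3\,dx$,
\[
\langle Q(U),S_NU\rangle=\tfrac12b(z^-,z^+,S_Nz^+)+\tfrac12b(z^+,z^-,S_Nz^-)+c(B,B,S_NB).
\]
Lemma \ref{lem:flux} covers the first two terms. For the third we may again assume that $B$ has bounded spectrum. The form $c$ is antisymmetric in $B_1$ and $B_3$, and $c(B^\flat,B^\flat,(1-S_N)B^\sharp)=0$. Expanding as in \eqref{split}, we find
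\[
c(B,B,S_NB)=c(B^\sharp,B^\sharp,B^\flat+S_NB^\sharp)+c(B^\flat,B^\sharp,S_NB^\sharp)+c(B^\sharp,B^\flat,S_NB^\sharp).
\]
By \eqref{lorentz} and Bernstein's inequality, the first two terms on the right are bounded by
\[
CN\big(\|\nabla B^\flat\|_{L^\infty}+N^\beta\|B^\sharp\|\big)\|B^\sharp\|^2 .
\]
In the last term only frequencies up to $3N$ contribute. Put $J=\curl P_{3N}B^\sharp$. Since $K_N$ is even, the term equals
\[
\frac12\iint K_N(x-y)\,\Big(J(x)\times\big(B^\flat(x)-B^\flat(y)\big)\Big)\cdot J(y)\,dy\,dx .
\]
This is at most $CN^{-1}\|\nabla B^\flat\|_{L^\infty}\|J\|^2\le CN\|\nabla B^\flat\|_{L^\infty}\|B^\sharp\|^2$.

By \eqref{lowhigh}, the proof of Proposition \ref{prop:lei} now gives \eqref{lei} with $C_1$ replaced by $g(N)=C(1+N)$. Take $t_0=0$ and $\theta_j=4^{-j}\theta$. Then \eqref{small} holds if $(N_0^{1/2}+N_0^{3/2})E_0^{1/2}$ is below an absolute constant. So we may take $N_0$ to be a small multiple of $\min\{E_0^{-1},E_0^{-1/3}\}$. Since $\sup_jt_j\le CN_0^{-2}$, we conclude by \eqref{indA} and \eqref{sob}.
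\end{proof}

\subsection{Regularity results with boundary}\label{sec:domain}

Let $\Omega$ be as in Theorem \ref{thm:domain}. A product of two low modes of the Stokes operator has components at all frequencies, so the proof of Lemma \ref{lem:flux} fails. Instead of the energy above a given frequency, we measure the distance to a ball in a subcritical space.

Let $H=L^2_\sigma(\Omega)$, let $A$ be the Stokes operator, and put $V=D(A^{1/2})$, so that $\|A^{1/2}w\|=\|\nabla w\|$. From now on $P_N=\mathbf 1_{[0,N^2]}(A)$, $q=2n$, and $q'$ is the conjugate exponent. We use the following classical facts; see \cite{Galdi} for (S1) and \cite{Giga81,Giga86,BS,Ukai} for (S2) and (S3).
\begin{enumerate}[label=(S\arabic*),leftmargin=*]
\item $D(A^j)$ embeds continuously in $H^{2j}(\Omega)$ for every integer $j\ge1$. Smooth solenoidal fields with compact support are dense in $V\cap L^q$.
\item The semigroup $e^{-tA}$ is bounded and strongly continuous on $L^r_\sigma$ for $1<r<\infty$. For $1<r\le r_1<\infty$ and $0<t\le1$,
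\[
\|e^{-tA}\PP\divr F\|_{L^{r_1}}\le Ct^{-\frac12-\frac n2(\frac1r-\frac1{r_1})}\|F\|_{L^r}.
\]
\item Mild solutions of the Navier-Stokes equations in $C([0,T];H\cap L^q)$ are smooth in $\overline\Omega\times\,]0,T[$.
\end{enumerate}
On $L^q_\sigma$ we use the equivalent norm $\|v\|_X=\sup_{t\ge0}\|e^{-tA}v\|_{L^q}$, in which $e^{-tA}$ is a contraction. By (S1) there is $\kappa=\kappa(n)\ge1$ such that
\begin{equation}\label{bern2}
\|P_Nw\|_X+\|P_Nw\|_{W^{1,\infty}}\le CN^\kappa\|w\|\qquad\text{for }N\ge1 .
\end{equation}
The H\"older and Sobolev inequalities give, for $w\in V$,
\begin{equation}\label{GN}
\big\||v||w|\big\|\le C\|v\|_{L^q}\|w\|^{1/2}\|\nabla w\|^{1/2}.
\end{equation}

An approximating sequence on $\Omega$ is defined by (a) and (b) with $L=A$, and by the following form of (c): there are $r_k\to0$ in $L^1_{\rm loc}([0,\infty[;L^{q'})$ such that
\[
\frac d{dt}\langle u_k,\phi\rangle+\langle\nabla u_k,\nabla\phi\rangle+b(u_k,u_k,\phi)=\langle r_k,\phi\rangle\qquad\text{for all }\phi\in V\cap L^q .
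\]
By (S1) and \eqref{GN}, a Leray-Hopf solution with the strong energy inequality gives a constant such sequence. For arbitrary $u_0\in H$, Leray's regularization with drift $P_ku_k$ gives another. The drift is bounded by \eqref{bern2}, so the usual contraction argument yields a global solution with the energy equality. Its residual is $r_k=((1-P_k)u_k\cdot\nabla)u_k$, and \eqref{GN} gives $\|r_k\|_{L^{q'}}\le Ck^{-1/2}\|\nabla u_k\|^2$.

Lemmas \ref{lem:limit} and \ref{lem:cc} hold with $A^{1/2}$ in place of $|D|$ and \eqref{bern2} in place of \eqref{bern}. We define weak solution sets as before. For $M\ge0$ let
\[
\mathcal B_M=\{v\in H\cap L^q:\|v\|_X\le M\},\qquad
\D(t,M)=\liminf_{k\to\infty}\dist_H(u_k(t),\mathcal B_M).
\]
Like $E_N$, the quantity $\D$ counts the defect as well as the limit. The set $\mathcal B_M$ is convex and closed in $H$, so $\D(t,M)=0$ implies $u(t)\in\mathcal B_M$.

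\begin{lemma}\label{lem:strong}
For each $M\ge0$ there are $T_0\in\,]0,1]$ and $C_0$, with $C_0T_0^{1/4}\le1$, such that the following holds. Let $s\in\G$ and $v_k^0\in\mathcal B_{M+2}$. Then the mild solution $v_k$ with $v_k(s)=v_k^0$ exists on $[s,s+T_0]$. On this interval, with $w_k=u_k-v_k$,
\begin{gather}
\|v_k(t)\|_X\le\|v_k^0\|_X+C_0(t-s)^{1/4},\label{grow}\\
\|w_k(t)\|^2+\int_s^t\|\nabla w_k\|^2dt'\le2\|w_k(s)\|^2+o(1),\label{rel}
\end{gather}
where $o(1)\to0$ uniformly in $t$ as $k\to\infty$.
\end{lemma}

\begin{proof}
We drop the index $k$. For $r\in\{2,q\}$, (S2) gives
\[
\|e^{-tA}\PP\divr(v\otimes z)\|_{L^r}\le Ct^{-3/4}\|v\|_{L^q}\|z\|_{L^r},
\]
and likewise with the factors exchanged. Picard iteration therefore converges in $C([s,s+T_0];H\cap L^q)$, with $T_0$ depending only on $M$ and $\Omega$, and it gives \eqref{grow}. Since $v\otimes v\in L^2_{t,x}$, the solution lies in $L^2_tV$ and satisfies the energy equality.

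Differentiate $\langle e^{-\epsilon A}u,v\rangle$ and let $\epsilon\to0$, which \eqref{GN} permits. We obtain
\begin{align*}
\frac d{dt}\langle u,v\rangle+2\langle\nabla u,\nabla v\rangle
&=-b(u,u,v)+b(v,u,v)+\langle r,v\rangle\\
&=-b(w,w,v)+\langle r,v\rangle .
\end{align*}
Together with (b) and the energy equality for $v$, this yields
\[
\|w(t)\|^2+2\int_s^t\|\nabla w\|^2dt'\le\|w(s)\|^2+2\int_s^tb(w,w,v)\,dt'+o(1).
\]
By \eqref{GN}, $2|b(w,w,v)|\le\|\nabla w\|^2+C(M+3)^4\|w\|^2$. Gronwall's inequality gives \eqref{rel} after decreasing $T_0$.
\end{proof}

The next lemma improves the stability estimate \eqref{rel} to a decay estimate. The price is a short delay and a slightly larger ball. Put $\gamma=1/(5\kappa)$.

\begin{lemma}\label{lem:decay}
For each $M\ge0$ there is $\delta_0>0$ with the following property. Let $s\in\G$, $M'\le M+1$ and $\D(s,M')<\delta\le\delta_0$. Then there is $s'\in\G\,\cap\,]s,s+\delta^\gamma[$ with
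\[
\D(s',M'+\delta^\gamma)<\delta/2 .
\]
\end{lemma}

\begin{proof}
Along a subsequence we can write $u_k(s)=y_k+z_k$ with $y_k\in\mathcal B_{M'}$ and $\|z_k\|\le\delta$. Set
\[
N=\delta^{-1/(2\kappa)},\qquad\tau=100N^{-2}=100\,\delta^{1/\kappa}.
\]
By \eqref{bern2}, $\|P_Nz_k\|_X\le C\delta^{1/2}$. We take $\delta_0\le1$ so small that $\tau\le\min\{T_0,\delta^\gamma\}$ and $C\delta^{1/2}+C_0\tau^{1/4}\le\delta^\gamma$. Apply Lemma \ref{lem:strong} with $v_k^0=y_k+P_Nz_k$. Then $v_k(t)\in\mathcal B_{M'+\delta^\gamma}$ for $t\in[s,s+\tau]$, and
\[
P_Nw_k(s)=0,\qquad\|w_k(s)\|\le\delta .
\]

We first show that the low frequencies of $w_k$ stay small. We have $(\partial_t+A)P_Nw_k=F_k$, where for $\phi\in H$
\[
\langle F_k,\phi\rangle=\int_\Omega(w_k\otimes w_k+v_k\otimes w_k+w_k\otimes v_k):\nabla P_N\phi\,dx+\langle r_k,P_N\phi\rangle .
\]
We use \eqref{bern2}, \eqref{GN} and $\|\nabla P_N\phi\|\le N\|\phi\|$. With constants depending on $M$ and $\Omega$, they give
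\[
\|F_k\|\le CN^\kappa\|w_k\|^2+CN\|w_k\|^{1/2}\|\nabla w_k\|^{1/2}+CN^\kappa\|r_k\|_{L^{q'}} .
\]
By Duhamel's formula, \eqref{rel} and H\"older's inequality in time,
\[
\limsup_{k\to\infty}\sup_{[s,s+\tau]}\|P_Nw_k\|\le CN^\kappa\delta^2+CN\tau^{3/4}\delta\le C\big(\delta^{1/2}+N^{-1/2}\big)\delta\le\frac\delta4,
\]
provided $\delta_0$ is small.

The high frequencies are controlled by the dissipation. By Fatou's lemma and \eqref{rel},
\[
\frac1\tau\int_s^{s+\tau}\liminf_{k\to\infty}\|(1-P_N)w_k\|^2dt\le\frac{2\delta^2}{\tau N^2}=\frac{\delta^2}{50}.
\]
So there is $s'\in\G\,\cap\,]s,s+\tau[$ with $\liminf_k\|(1-P_N)w_k(s')\|\le\delta/5$. At this time $\liminf_k\|w_k(s')\|<\delta/2$.
\end{proof}

\begin{proposition}\label{prop:eps}
For each $M\ge0$ there is $\delta_1>0$ with the following property. If $s\in\G$ and $\D(s,M)<\delta_1$, then $u$ is smooth in $\overline\Omega\times\,]s+T_0/4,s+T_0[$.
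\end{proposition}

\begin{proof}
Choose $\delta_1\le\delta_0$ with $\sum_{j\ge0}(2^{-j}\delta_1)^\gamma\le T_0/4$. Repeated use of Lemma \ref{lem:decay} gives times $s_j\in\G\cap[s,s+T_0/4]$ and radii $M_j\le M+1$ such that
\[
\D(s_j,M_j)<2^{-j}\delta_1 .
\]
Let $t\in[s+T_0/4,s+T_0]$. Lemma \ref{lem:strong}, started at time $s_j$, gives $\D(t,M+2)\le2^{1-j}\delta_1$ for every $j$. Hence $u(t)\in\mathcal B_{M+2}$.

On this interval $u\otimes u\in L^2_{t,x}$, so $u$ satisfies the energy equality there. Apply \eqref{rel} to the constant sequence $u$. It shows that $u$ agrees with the mild solution starting from $u(s+T_0/4)$. This solution is smooth by (S3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:domain}]
Existence was shown above. By \eqref{bern2} there is $M$ such that $P_1u_k(t)\in\mathcal B_M$ for all $k$ and $t$. Since $\|(1-P_1)w\|\le\|\nabla w\|$,
\[
\D(t,M)\le\liminf_{k\to\infty}\|\nabla u_k(t)\| .
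\]
Let $T_0$ and $\delta_1$ belong to this $M$. The dissipation and its defect have finite total mass, so there is $T$ with
\[
\int_T^\infty\|\nabla u\|^2dt+\lambda\big([0,\infty]\times[T,\infty[\big)<\tfrac14T_0\delta_1^2 .
\]
Let $t>T+T_0$. By \eqref{cc2} and Fatou's lemma, the interval $[t-3T_0/4,t-T_0/2]$ contains a time $s\in\G$ with $\D(s,M)<\delta_1$. By Proposition \ref{prop:eps}, $u$ is smooth near time $t$.

For the explicit bounds take $M=0$ instead, so that $\D(s,0)=\lim_k\|u_k(s)\|$ for $s\in\G$. In a bounded domain, Poincar\'e's inequality and Lemma \ref{lem:gronwall} give $\D(s,0)\le e^{-cs}\|u_0\|$. Proposition \ref{prop:eps} then yields the logarithmic bound. In the half-space, it shows that $u$ is smooth for $t>T_0$ whenever $\|u_0\|<\delta_1$. The scaling $u\mapsto Ru(Rx,R^2t)$ preserves approximating sequences and multiplies $\|u_0\|$ by $R^{1-n/2}$. This gives $T_*=C\|u_0\|^{4/(n-2)}$.
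\end{proof}

\begin{remark}
The theorems assert neither regularity nor uniqueness before $T_*$. They also do not cover a solution which is only known to satisfy \eqref{SEI} for $s=0$. Both iterations restart infinitely often, and they need the energy inequality at the new starting times, either for the solution or for a sequence approximating it.
\end{remark}

\appendix

\section{A Gronwall lemma on a set of full measure}

\begin{lemma}\label{lem:gronwall}
Let $s<t$ be in $\G$, let $a>0$ and $c\ge0$, and let $y$ be bounded and measurable on $\G\cap[s,t]$. Suppose that
\[
y(t)+a\int_{s'}^ty\,dt'\le y(s')+c\,(t-s')\qquad\text{for all }s'\in\G\cap[s,t].
\]
Then $y(t)\le e^{-a(t-s)}y(s)+c/a$.
\end{lemma}

\begin{proof}
Put $z=y-c/a$ and $Z(s')=z(t)+a\int_{s'}^tz\,dt'$. The hypothesis says that $Z\le z$ on $\G\cap[s,t]$. Hence $Z'=-az\le-aZ$ almost everywhere. It follows that
\[
z(t)=Z(t)\le e^{-a(t-s)}Z(s)\le e^{-a(t-s)}y(s). \qedhere
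\]
\end{proof}

\end{document}
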